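\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jk}{\langle\kappa\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Generic metrics admit no magnetohydrostatic equilibria\\ with sheared nested tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grad predicted that resonances prevent the existence of smooth magnetohydrostatic equilibria with nested invariant tori, except in special geometries. We prove this prediction for sheared equilibria and generic Riemannian metrics. On any oriented three-manifold there is a residual set of smooth metrics for which the rotational transform is constant on every family of nested tori of every smooth equilibrium, or equivalently of every smooth steady Euler flow. The result is local and covers force-free and harmonic fields. It requires no stability, smallness or Diophantine assumption, and the pressure and current profiles are arbitrary. For regular level sets of the pressure, it holds within each conformal class. The proof pulls the equations back to a fixed domain by Piola transforms and uses a frequency weight for which the linearized energy of any sheared equilibrium is coercive.
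\end{abstract}

\tableofcontents

\section{Introduction}

On an oriented Riemannian three-manifold $(M,g)$, a magnetohydrostatic equilibrium is a vector field $B$ and a function $p$ such that
\begin{equation}\label{eq:mhs}
\curl B\times B=\nabla p,\qquad \Div B=0 .
\end{equation}
The same system describes steady flows of an ideal fluid, with Bernoulli function $-p$. By Arnold's theorem \cite{Arn}, the compact regular level sets of $p$ consist of tori on which the field lines are straight in suitable angles. Their slope is the rotational transform, and its variation from one torus to the next is the magnetic shear.

A sheared family of tori contains a dense set of tori with closed field lines, and each of them imposes infinitely many solvability conditions \cite{New,Ham}. This led Grad \cite{Gra} to predict that smooth equilibria with nested tori do not exist in general. One reading of his prediction is that such equilibria must be symmetric \cite{CDG}. It has recently been disproved in Euclidean space \cite{GLT,Lan,EPP,LS}, and some of the counterexamples are sheared, both with pressure \cite{Lan} and in vacuum \cite{Sen}. These constructions choose the geometry together with the solution. They leave open the other reading, that a \emph{generic} geometry carries no sheared equilibrium.

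Cardona, Duignan and Perrella \cite{CDP} studied Grad's problem on Riemannian manifolds. They fix an equilibrium and prove that it has no Killing symmetry for most of the metrics for which it remains an equilibrium. This does not say what happens when the metric is chosen first. The non-existence results that we know of prescribe part of the solution, such as the topology of the field \cite{EP25} or the proportionality factor of a force-free field \cite{EP16}, or concern perturbations of a slab equilibrium \cite{HK,PNZ}.

We prove that \textbf{a generic metric admits no smooth equilibrium with sheared nested tori}, even locally (Theorem~\ref{th:main}). If the tori are regular levels of the pressure, a generic conformal factor is enough (Theorem~\ref{th:conf}). To our knowledge, these are the first generic non-existence results for sheared equilibria in which no part of the solution is prescribed.

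Our starting point is the method of Robin and Roussel \cite{RR} for differentiating harmonic fields with respect to the domain. They pull back each field by the Piola transform of its degree as a differential form, so that $\curl$ and $\Div$ are unchanged and the geometry enters through a single matrix. We apply this to the unknown embedding that straightens the field lines. The linearized equations then have only one coefficient that depends on the angles.

Two difficulties remain. First, the linearized energy \cite{BFKK} may be indefinite at arbitrarily high frequencies. Shear makes the radial frequency drift along field lines, and we show that a weight with growth exponent $S$ in this frequency reduces the indefinite terms by a factor $1/S$. This is a stationary version of the weights used for inviscid damping \cite{BM} and of radial point estimates \cite{Vas}. Second, an equilibrium depends on free functions, which could compensate a given perturbation of the metric. We exclude this by an entropy count, in the spirit of \cite{KT,Man}.

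The plan of the article is the following.
\begin{itemize}
\item Section~\ref{sec:pre} defines the shear, introduces flux coordinates and sorts the sheared equilibria into countably many compact classes.
\item Section~\ref{sec:main} states and proves the two theorems.
\item Section~\ref{sec:euclid} draws a consequence for tori in Euclidean space, and Section~\ref{sec:concl} lists the questions that are not settled here.
\item Appendix~\ref{app} contains the classical construction of flux coordinates.
\end{itemize}

\section{Prerequisites}\label{sec:pre}

The manifold $M$ may be non-compact or have a boundary. Smooth metrics carry the topology of $C^\infty$ convergence on compact sets. They form a Baire space, and so does each conformal class. An equilibrium is a smooth solution of \eqref{eq:mhs} on any open subset of the interior of $M$. We write $\T=\R/2\pi\Z$.

\subsection{Nested tori and magnetic shear}

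\begin{definition}
A \emph{family of nested tori} of $B$ is a smoothly embedded copy of $(\psi_-,\psi_+)\times\T^2$ on which $B$ has no zero and is tangent to each torus $\{\psi\}\times\T^2$.
\end{definition}

On such a family $i_B\mathrm{vol}=d\psi\wedge\sigma_\psi$, where $\sigma_\psi$ is a closed one-form on $\T^2$ without zeros. Its cohomology class is therefore non-zero. The line it spans in $H^1(\T^2;\R)$ is the \emph{rotational transform}, and the derivative of this line with respect to $\psi$ is the \emph{shear}.

A \emph{pressure torus} is a compact connected component of a level set of $p$ on which $dp\neq0$. The nearby level sets form a family of nested tori \cite{Arn}.

\subsection{Hodge matrices and flux coordinates}

In a chart, we describe the metric by its \emph{Hodge matrix} $A=g/\sqrt{\det g}$. It maps the components of $i_B\mathrm{vol}$ to those of $B^\flat$. We have $g=A/\det A$, the volume density is $1/\det A$, and conformal metrics have proportional Hodge matrices. The pullback of a matrix field by an immersion $X$ is
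\[
X^*A=|\det\nabla X|^{-1}\,\nabla X^{T}\,(A\circ X)\,\nabla X .
\]
We use coordinates $(v,\theta_1,\theta_2)$ on $\R\times\T^2$ and split vectors as $y=(y^v,y^\theta)=(y^v,y^1,y^2)$. From here until the appendix, $\nabla$, $\curl$, $\Div$ and $\times$ are the flat operations in these coordinates. The next proposition recalls the coordinates of Hamada \cite{Ham} and Boozer \cite{Boo}. It is proved in Appendix~\ref{app}.

\begin{proposition}\label{pr:coord}
Suppose that the rotational transform is not constant on a family of nested tori of an equilibrium. Then a subfamily is parametrized by an embedding $X:I\times\T^2\to M$, where $I\subset[-\frac14,\frac14]$ is a compact interval with $0$ in its interior, with the following properties. Set $\alpha=X^*A$ and $\cJ=1/\det\alpha$. In these coordinates, $\cB=\cJ B$ and $\beta=\alpha\cB$ satisfy
\begin{equation}\label{eq:nf}
\cB=\rho(v)\,(0,1,v),\quad \rho\neq0,\qquad \curl\beta=\cC=(0,\nu_1(v),\nu_2(v)),
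\end{equation}
and one of the following holds:
\begin{itemize}
\item[\rm(H)] $\cJ$ depends only on $v$;
\item[\rm(F)] $\beta$ depends only on $v$, and $\cC$ is parallel to $\cB$.
\end{itemize}
For a family of pressure tori we may take case {\rm(H)}. Moreover, if $I$ is not required to contain $0$, every pressure torus with non-zero shear is an interior torus of such a parametrization.
\end{proposition}

We call \emph{profiles} the functions $(\rho,\nu,\cJ)$ of $v$ in case (H), and $(\rho,\nu,\beta)$ in case (F).

\subsection{Compact classes of equilibria}

Choose a countable dense set of embeddings of $[-1,1]\times\T^2$ in $M$. The interiors of their images are diffeomorphic to open subsets of $(-\pi,\pi)^3$, and every two-sided embedded torus in the interior of $M$ lies in one of them. After shrinking $I$, we may thus assume that $X$ takes its values in one of countably many compact sets $Q$, each contained in a chart, and that $I$ has rational endpoints.

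A \emph{class} is given by $Q$, $I$, one of the cases (H) and (F), and two positive integers $N$ and $N'$. We will fix an integer $S$ depending only on $N$, and we set
\[
n=2S+6,\qquad k=100n .
\]
A \emph{datum} of this class for the metric $g$ is a map $X:I\times\T^2\to Q$ together with profiles, which satisfy \eqref{eq:nf}, the condition (H) or (F), and
\begin{gather*}
N^{-1}\le\alpha\le N,\qquad |\rho|\ge N^{-1},\qquad |X(x)-X(x')|\ge N^{-1}\operatorname{dist}(x,x'),\qquad \|\text{profiles}\|_{C^1}\le N,\\
\|X\|_{W^{k,\infty}}+\|\text{profiles}\|_{W^{k,\infty}}\le N' .
\end{gather*}
By the Arzel\`a--Ascoli theorem, the set $\cE$ of metrics that admit a datum of a given class is closed. Every parametrization given by Proposition~\ref{pr:coord} yields a datum: choose first $N$, and then $N'$.

\section{Generic absence of shear}\label{sec:main}

\begin{theorem}\label{th:main}
There is a residual set of smooth metrics on $M$ for which the rotational transform is constant on every family of nested tori of every equilibrium.
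\end{theorem}

\begin{theorem}\label{th:conf}
Every conformal class on $M$ contains a residual set of metrics for which the shear vanishes on every pressure torus of every equilibrium.
\end{theorem}

We will show that each set $\cE$ has empty interior. Section~\ref{ss:lin} derives a linear system for the high frequencies of a datum. Section~\ref{ss:energy} estimates its solutions, and Section~\ref{ss:res} exhibits sources for which it has none. Section~\ref{ss:reg} shows that the nonlinear errors are negligible, and Section~\ref{ss:proof} contains the counting argument.

We fix a class and a smooth metric $g_0$ with Hodge matrix $A_0$. We consider data for Hodge matrices $A=A_0+h$, where $\|h\|_{C^{n+3}}\le\eps$ and $\eps$ is small. The letter $K$ denotes a large integer and $m\in\Z^2$ the frequency in $\theta$. Constants $C_N$ depend only on $N$, and in particular not on $S$. Constants $C$ may depend on the class, on $A_0$ and on any fixed cutoff or exponent, but not on $K$, $h$, $\eps$ or the datum. The $L^2$ norm is written $\|\cdot\|$.

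A function $\gamma$ depending on $K$ is \emph{slow} if $\|\nabla_\theta^j\gamma\|_{C^n}\le C_jK^{2j/3}$ for every $j\ge0$. Products and smooth functions of slow functions are slow. The part of a slow function with frequencies $|m|\ge K^{3/4}$ is $O(K^{-\infty})$ in $C^n$.

\subsection{Linearization on a fixed domain}\label{ss:lin}

Let $\Pi_\lambda$ be a smooth Fourier truncation in $\theta$, equal to $1$ for $|m|\le\lambda/2$ and to $0$ for $|m|\ge\lambda$. For a datum, set
\[
\bar X=\Pi_{K^{2/3}}X,\qquad \tilde X=X-\bar X,\qquad y=(\nabla\bar X)^{-1}\tilde X,\qquad \bar\alpha=\bar X^*A_0,\qquad D=\partial_1+v\,\partial_2 .
\]
The field $y$ is the good unknown of Alinhac \cite{Ali}. The matrices $\nabla\bar X$ and $\bar\alpha$ are slow, and $(2N)^{-1}\le\bar\alpha\le2N$. We study the following system for $u=(b,q,\eta,Y)$, with values in $\R^3\times\R\times\R\times\R^2$:
\begin{subequations}\label{eq:sys}
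\begin{align}
\Div b&=KF,\label{eq:s1}\\
\bar\alpha b+(-a\cdot Y,\ \eta a)+G&=\nabla q,\label{eq:s2}\\
D\eta&=b^v,\label{eq:s3}\\
DY&=\mu\, b^\theta+\eta z+H.\label{eq:s4}
\end{align}
\end{subequations}
Here $a=(\nu_2,-\nu_1)/\rho$ and
\[
\mu=\mathrm{Id},\quad z=\frac{\cJ}{\rho}\Big(\frac{\cB^\theta}{\cJ}\Big)'\quad\text{in case (H)},\qquad
\mu=\begin{pmatrix}0&0\\-v&1\end{pmatrix},\quad z=(0,1)\quad\text{in case (F)}.
\]
These coefficients depend only on $v$ and are bounded by $C_N$. We also define
\[
\cL(h)=\big((X^*h)\cB,\ \tr(\alpha^{-1}X^*h)\,\cB^\theta\big),
\]
where the second entry is replaced by $0$ in case (F).

\begin{lemma}\label{le:lin}
Let $I'\subset I$ be an interval and $\delta=\|\tilde X\|_{C^{n+3}(I'\times\T^2)}$. On $I'\times\T^2$ there is a solution $u$ of \eqref{eq:sys}, bounded in $C^n$, with $F=0$ and
\begin{equation}\label{eq:source}
(G,H)=\cL(h)+\text{\rm slow}+O_{C^n}\big((\delta+\eps)^2\big).
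\end{equation}
The field $y$ is a linear combination of $\eta$, $Y$ and $q$ with bounded coefficients depending only on $v$.
\end{lemma}

\begin{proof}
For $\Phi=\mathrm{id}+ty$, the Piola transforms of one-forms and two-forms are $\Phi^1w=\nabla\Phi^Tw\circ\Phi$ and $\Phi^2w=\det\nabla\Phi\,(\nabla\Phi)^{-1}w\circ\Phi$. With $\bar\beta=\bar\alpha\cB$, they satisfy $(\Phi^*\bar\alpha)\,\Phi^2\cB=\Phi^1\bar\beta$. As in \cite{RR}, we differentiate at $t=0$. Since $\Div\cB=0$, this gives
\[
\frac{d}{dt}\Big|_{t=0}(\Phi^*\bar\alpha)\,\cB=\bar\alpha b+\curl\bar\beta\times y+\nabla(\bar\beta\cdot y),\qquad b:=\curl(y\times\cB).
\]
The maps $\bar X\circ\Phi$ and $\bar X+t\tilde X$ agree to first order in $t$, and $\bar\beta-\beta=O(\delta+\eps)$ in $C^{n+1}$. Taylor's formula therefore yields
\[
\beta=\bar\beta+\bar\alpha b+\cC\times y+\nabla(\beta\cdot y)+(X^*h)\cB+O_{C^n}\big((\delta+\eps)^2\big).
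\]
By \eqref{eq:nf}, $\beta=\beta_0(v)+\nabla\varphi$, where $\beta_0$ is the average in $\theta$ and $\varphi$ has zero average. Set $q=\varphi-\beta\cdot y$ and $\eta=\rho y^v$. Then
\[
\cC\times y=(-\rho\,a\cdot y^\theta,\ \eta a),\qquad b^v=D\eta,\qquad \rho Dy^\theta=b^\theta+y^v(\cB^\theta)'+\cB^\theta\Div y .
\]

In case (H) we take $Y=\rho y^\theta$, and \eqref{eq:s2} follows because $\bar\beta-\beta_0$ is slow. The expansion of the volume density is
\[
\cJ=1/\det\bar\alpha+\Div(\cJ y)-\cJ\tr(\alpha^{-1}X^*h)+O_{C^n}\big((\delta+\eps)^2\big).
\]
As $\cJ=\cJ(v)$ is slow, this determines $\Div y$ and gives \eqref{eq:s4}.

In case (F) we take $Y=(0,\rho(y^2-vy^1))$, so that $\rho y=(\eta,Y)+y^1\cB$. Since $a\cdot\cB^\theta=0$, we again obtain \eqref{eq:s2}. The scalar product of the equation for $Dy^\theta$ with $(-v,1)$ gives \eqref{eq:s4} with $H=0$. Finally $\varphi=0$ and $\beta_0\cdot\cB\ge N^{-3}$, so $y^1$ is recovered from $q=-\beta_0\cdot y$.
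\end{proof}

\subsection{A weighted energy estimate}\label{ss:energy}

We always work on a compact subinterval of the interior of $I$. Using a partition of unity outside of it, we extend the coefficients to $v\in\R$ in such a way that $\bar\alpha-\mathrm{Id}$, $a$, $\mu$, $z$ and $\rho$ are supported in $I$. Their pointwise bounds are preserved.

Let $K\kappa$ be the Fourier variable dual to $v$, and $\jk=(1+\kappa^2)^{1/2}$. We introduce the Fourier multipliers and the norm
\[
W_\pm=e^{\pm S\operatorname{arcsinh}\kappa},\qquad \|w\|_*=\|W_+w\|+\|W_-w\| .
\]
This norm is equivalent to $\sum_{j\le S}K^{-j}\|\partial_v^jw\|$, with constants depending on $S$. Since the integral of $e^{-2S|\operatorname{arcsinh}\kappa|}$ is at most $2/S$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trace}
\|w(0,\cdot)\|_{L^2(\T^2)}\le (K/S)^{1/2}\|w\|_* .
\end{equation}
Let $V$ be one of the weights $W_\pm$ and $\jk^{-1}W_\pm$. Then $|V(\kappa)-V(\kappa')|\le C|\kappa-\kappa'|\langle\kappa-\kappa'\rangle^{2S+1}V(\kappa')$. By Young's inequality, every $\gamma\in C^n$ that is constant for $|v|\ge1$ satisfies
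\begin{equation}\label{eq:comm}
\|V(\gamma w)-\gamma Vw\|\le CK^{-1}\|\gamma\|_{C^n}\|Vw\| .
\end{equation}
In particular, for large $K$, multiplication by any coefficient of \eqref{eq:sys} has norm at most $C_N$ for each of these weights.

The shear is used in the following lemma.

\begin{lemma}\label{le:transport}
Let $w\in C^n$ be supported in $|v|\le\frac14$, with frequencies $K/2\le|m|\le4K$. For large $K$,
\[
\|Vw\|\le \frac8S\,\|\jk VDw\| .
\]
\end{lemma}

\begin{proof}
We treat each mode $m$ separately. The Fourier transform of $Dw$ is $im_1\hat w-(m_2/K)\partial_\kappa\hat w$, so
\[
\operatorname{Re}\int\jk V^2\,\widehat{Dw}\,\overline{\hat w}\,d\kappa=\frac{m_2}{2K}\int(\jk V^2)'\,|\hat w|^2\,d\kappa .
\]
The function $(\jk V^2)'$ has constant sign and modulus at least $(2S-1)V^2$. This proves the claim if $|m_2|\ge K/4$. Otherwise $|m_1+vm_2|\ge K/4$ for $|v|\le\frac12$. Dividing by this function and using \eqref{eq:comm}, we get $\|Vw\|\le CK^{-1}\|VDw\|$.
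\end{proof}

\begin{lemma}\label{le:energy}
Let $u$ be defined on $\R\times\T^2$, with frequencies $K/2\le|m|\le4K$ and with $n$ rapidly decreasing continuous derivatives. Suppose that $\eta$ and $Y$ are supported in $|v|\le\frac14$. For large $K$, equations \eqref{eq:s1} and \eqref{eq:s2} imply
\begin{equation}\label{eq:ell}
\|(b,Kq)\|_*\le C_N\big(\|(F,G,\eta)\|_*+\|\jk^{-1}Y\|_*\big),
\end{equation}
and equations \eqref{eq:s1}, \eqref{eq:s3} and \eqref{eq:s4} imply
\begin{equation}\label{eq:tra}
\|\eta\|_*+\|\jk^{-1}Y\|_*\le\frac{C_N}{S}\,\|(b,F,H)\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Let $W=W_\pm$. Equation \eqref{eq:s1} controls one more radial derivative of $b^v$:
\begin{equation}\label{eq:bv}
\|\jk Wb^v\|\le5\|Wb\|+\|WF\| .
\end{equation}
We obtain \eqref{eq:tra} by applying Lemma~\ref{le:transport} to $\eta$ with $V=W$, and then to $Y$ with $V=\jk^{-1}W$.

Now set $T=\|W(F,G,\eta)\|+\|\jk^{-1}WY\|$. The angular components of \eqref{eq:s2} give $K\|Wq\|\le C_N(\|Wb\|+T)$. We apply $W$ to \eqref{eq:s2} and take the Hermitian product with $Wb$. The gradient contributes at most $K\|Wq\|\|WF\|$. The term containing $Y$ is paired only with $b^v$, so it contributes at most $C_N\|\jk^{-1}WY\|\|\jk Wb^v\|$. By \eqref{eq:comm} and \eqref{eq:bv},
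\[
\frac1{4N}\|Wb\|^2\le\operatorname{Re}\langle W(\bar\alpha b),Wb\rangle\le C_NT\big(\|Wb\|+T\big),
\]
which proves \eqref{eq:ell}.
\end{proof}

If $S$ is large in terms of $N$, the two estimates combine into
\begin{equation}\label{eq:global}
[u]:=\|(b,Kq,\eta)\|_*+\|\jk^{-1}Y\|_*\le C_N\|(F,G,H)\|_* .
\end{equation}

We now localize. A \emph{cutoff} is an operator $\chi=\psi(v)P$, where $\psi\in C_c^\infty$ is supported in the interval on which we work and $P$ is the multiplier $\varpi(m/K)$, with $\varpi\in C_c^\infty(\{\frac12<|m|<4\})$. We write $\chi\prec\tilde\chi$ if $\tilde\psi$ and $\tilde\varpi$ are equal to $1$ near the supports of $\psi$ and $\varpi$.

\begin{proposition}\label{pr:local}
Let $u$ be a solution of \eqref{eq:sys} with $F=0$, bounded in $C^n$. If $\chi\prec\tilde\chi$, then
\[
[\chi u]\le C\|\tilde\chi(G,H)\|_*+O(K^{-\infty}).
\]
The same holds for the norms defined with $S+1$ in place of $S$.
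\end{proposition}

\begin{proof}
The cutoff commutes with $D$, $a$, $\mu$ and $z$. Hence $\chi u$ solves \eqref{eq:sys} with sources
\[
\big(K^{-1}\psi'Pb^v,\quad \chi G+\psi[P,\bar\alpha]b+(\psi'Pq,0,0),\quad \chi H\big).
\]
The convolution kernel of $P$ has first moment $O(K^{-1})$, so $[P,\bar\alpha]$ has norm $O(K^{-1})$ for $\|\cdot\|_*$. If $\chi\prec\chi'$, then $\psi[P,\bar\alpha](1-\chi')b=O(K^{-\infty})$ because $\bar\alpha$ is slow. The sources thus differ from $(0,\chi G,\chi H)$ by at most
\begin{equation}\label{eq:cut}
CK^{-1}[\chi'u]+O(K^{-\infty})
\end{equation}
in the norm $\|\cdot\|_*$. We apply \eqref{eq:global} along an arbitrarily long chain $\chi\prec\chi_1\prec\dots\prec\chi_j\prec\tilde\chi$, and use $[\chi_ju]\le CK$ at the last step. Our choice of $n$ makes \eqref{eq:comm}, and hence the whole argument, valid for $S+1$ as well.
\end{proof}

\subsection{Resonant sources}\label{ss:res}

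Assume now that $0$ is interior to the interval on which we work. The field lines of the torus $v=0$ are the circles $\theta_2=\mathrm{const}$. Let $\mathcal F_K$ be the space of real trigonometric polynomials $\phi(\theta_2)$ with frequencies $K\le|m_2|\le2K$. For $\phi\in\mathcal F_K$, set $f=\phi(\theta_2)e^{-(Kv/S)^2}$ and
\[
(b_0,H_0)=(f\cB,\ 3f\cB^\theta)\quad\text{in case (H)},\qquad
(b_0,H_0)=\big((f,0,-\partial_2^{-1}\partial_vf),\ 0\big)\quad\text{in case (F)}.
\]
The first choice is designed to give different periods to the closed field lines, and the second to push them off the torus.

\begin{proposition}\label{pr:res}
Let $\tilde\chi$ be a cutoff with $\tilde\psi=1$ near $0$ and $\tilde\varpi=1$ near $\{1\le|m|\le2\}$. Let $u$ be a solution of \eqref{eq:sys}, bounded in $C^n$, with $F=0$, $G=\bar\alpha b_0+G_1$ and $H=H_0+H_1$. If $S$ is large in terms of $N$, then
\[
\|\phi\|\le CK^{1/2}\|\tilde\chi(G_1,H_1)\|_*+O(K^{-\infty}).
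\]
\end{proposition}

\begin{proof}
Set $\Lambda=(S/K)^{1/2}\|\phi\|$. We have $W_\pm\le e^{S|\kappa|}$, and the Fourier transform of $e^{-(Kv/S)^2}$ is an absolute constant times $(S/K)e^{-(S\kappa)^2/4}$. Also, $\Div b_0$ equals $\rho v\partial_2f$ or $0$. It follows that
\[
\|(f,b_0,H_0)\|_*\le C_N\Lambda,\qquad \|K^{-1}\Div b_0\|_*\le CK^{-1}\Lambda .
\]
Choose $\chi\prec\chi'\prec\tilde\chi$, with $\chi$ satisfying the same conditions as $\tilde\chi$. Then $\chi$ changes $(\bar\alpha b_0,H_0)$ only by $O(K^{-\infty}\Lambda)$. By Proposition~\ref{pr:local} and \eqref{eq:cut}, the sources of $\chi u$ differ from $(0,\bar\alpha b_0,H_0)$ by at most $CR$, where
\[
R=\|\tilde\chi(G_1,H_1)\|_*+K^{-1}\Lambda+O(K^{-\infty}).
\]
Estimates \eqref{eq:global} and \eqref{eq:tra} bound $\|\chi\eta\|_*+\|\jk^{-1}\chi Y\|_*$ by $C_N\Lambda/S+CR$. The field $\chi b+b_0$ satisfies \eqref{eq:s1} and \eqref{eq:s2} with sources of size $CR$. By \eqref{eq:ell},
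\begin{equation}\label{eq:near}
\|\chi b+b_0\|_*+\|\chi\eta\|_*\le C_N\Lambda/S+CR .
\end{equation}

At $v=0$ we have $D=\partial_1$, so the left-hand sides of \eqref{eq:s3} and \eqref{eq:s4} have zero average in $\theta_1$. We write these equations as
\begin{align*}
D\chi\eta&=-f+(\chi b+b_0)^v&&\text{in case (F)},\\
D\chi Y^1&=2\rho f+(\chi b+b_0)^1+z^1\chi\eta+(\chi H-H_0)^1&&\text{in case (H)}.
\end{align*}
We average in $\theta_1$ at $v=0$, where $f=\phi$. By \eqref{eq:trace} and \eqref{eq:near},
\[
\|\phi\|\le\Big(\frac{C_N}S+\frac CK\Big)\|\phi\|+CK^{1/2}\|\tilde\chi(G_1,H_1)\|_*+O(K^{-\infty}).
\]
The first term is absorbed if $S\ge4C_N$ and $K$ is large.
\end{proof}

We now fix $S=S(N)$ so that \eqref{eq:global} and Proposition~\ref{pr:res} hold.

\subsection{Regularity along the tori}\label{ss:reg}

A datum comes with bounds on $k$ derivatives only, whereas the perturbations of the metric must be small in $C^\infty$. The next result shows that the high frequencies of a datum cannot mask such a perturbation.

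\begin{proposition}\label{pr:reg}
For every compact interval $I'$ in the interior of $I$ and every $\sigma>0$, there is $C$ such that every datum satisfies
\[
\|X-\Pi_\lambda X\|_{C^{n+3}(I'\times\T^2)}\le C\big(\lambda^{-\sigma}+\eps^{2/3}\big)\qquad\text{for all }\lambda\ge1 .
\]
\end{proposition}

\begin{proof}
Consider the statement
\begin{equation}\label{eq:ind}
\|X-\Pi_\lambda X\|_{L^2(I'\times\T^2)}\le C\big(\lambda^{-\sigma}+\eps^{4/5}\big)\qquad\text{for all }\lambda\ge1 .
\end{equation}
It holds for $\sigma=k$. Since $k\ge10(n+5)$, the Sobolev embedding and interpolation with $H^k$ bound the $C^{n+3}$ norm of $X-\Pi_\lambda X$ by $C$ times the power $9/10$ of its $L^2$ norm. It therefore suffices to show that \eqref{eq:ind} implies the same statement with exponent $6\sigma/5$ on any compact interval $I''$ in the interior of $I'$.

For $\lambda=K^{2/3}$, \eqref{eq:ind} gives $\delta^2\le C(K^{-6\sigma/5}+\eps)$ in Lemma~\ref{le:lin}. A cutoff reduces slow terms to $O(K^{-\infty})$. By Lemma~\ref{le:lin} and Proposition~\ref{pr:local},
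\[
\|\chi y\|\le C\big(K^{-6\sigma/5}+\eps\big)
\]
for every cutoff supported in the interior of $I'$. Now $\tilde X=\nabla\bar X\,y$ and $\nabla\bar X$ is slow. The part of $X$ with frequencies $K\le|m|\le2K$ therefore obeys the same bound on $I''\times\T^2$. It is also bounded by $CK^{-k}$. Summing the smaller of these two bounds over dyadic $K\ge\lambda/4$ gives $C(\lambda^{-6\sigma/5}+\eps|\log\eps|)$, which completes the induction.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:conf}}\label{ss:proof}

By Proposition~\ref{pr:coord}, we only need the countably many classes for which $0$ is interior to $I$. For each of them, we find metrics outside the closed set $\cE$ that are arbitrarily close to $g_0$, and conformal to $g_0$ in case (H). Since $g_0$ is arbitrary, both theorems follow.

\paragraph{Step 1: a family of metrics.}
We regard the chart containing $Q$ as a subset of $\T^3$. Let $E$ be the space of real trigonometric polynomials on $\T^3$ of degree at most $K^2$, with the $L^2$ norm. They are scalar in case (H) and take values in symmetric matrices in case (F). For $\xi\in E$, let $\mathsf h(\xi)$ be $\xi A_0$ in case (H) and $\xi$ in case (F), multiplied by a fixed smooth function that is compactly supported in the chart and equal to $1$ near $Q$.

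The ball $\Xi=\{\|\xi\|^2\le2\dim E\}$ has standard Gaussian measure at least $\frac12$. Since $\dim E\le CK^6$, the perturbations $h=K^{-r}\mathsf h(\xi)$ with $\xi\in\Xi$ satisfy
\[
\|h\|_{C^j}\le C_jK^{2j+6-r}\qquad\text{for all }j .
\]
Set $d=2n+12$, so that we can take $\eps=CK^{d-r}$. It is enough to prove that, for each $r\ge4d+7$ and all large $K$, one of the corresponding metrics lies outside $\cE$. Suppose on the contrary that all of them admit a datum.

We work on a fixed interval around $0$ in the interior of $I$. Proposition~\ref{pr:reg} with a large $\sigma$ gives $\delta\le C\eps^{2/3}$. Hence $\delta+\eps\le K^{-d-2}$, and the remainder in \eqref{eq:source} is $O(K^{-r-2})$. Proposition~\ref{pr:local}, with exponent $S+1$, shows that the solutions given by Lemma~\ref{le:lin} satisfy
\begin{equation}\label{eq:size}
\|\chi(b,\eta,Y)\|_*\le CK^{d-r}
\end{equation}
for every cutoff $\chi$.

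\paragraph{Step 2: counting the data.}
In dimension at most three, a bounded subset of $W^{k,\infty}$ can be covered by $\exp(Ct^{-3/(k-j)})$ sets of diameter $t\le1$ in $C^j$, for $j<k$ \cite{KT}. Since $k-n-3\ge6(d+2)$, the pairs $(X,\text{profiles})$ are covered by at most $\exp(CK^{1/2})$ closed cells of diameter $K^{-d-2}$ in $C^{n+3}$.

Fix a cell, and let $\Xi'$ be the compact set of those $\xi\in\Xi$ whose metric has a datum in this cell. We will prove that $\Xi'$ has Gaussian measure at most $2^{-K}$. This is a contradiction, since $\exp(CK^{1/2})2^{-K}<\frac12$ for large $K$.

\paragraph{Step 3: resonant directions.}
Choose a reference datum in the cell, belonging to some point of $\Xi'$, and mark the objects attached to it by the index $\circ$. Let $\psi_\circ(v)$ be smooth, supported in the interior of $I$, and equal to $1$ on the interval where we work. For $\phi\in\mathcal F_K$, define $w$ on the image of $X_\circ$ by $w\circ X_\circ=\psi_\circ f$ in case (H). In case (F), define it by
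\[
X_\circ^*w=\psi_\circ\left(\frac{\gamma\otimes\beta_\circ+\beta_\circ\otimes\gamma}{\beta_\circ\cdot\cB_\circ}-\frac{\gamma\cdot\cB_\circ}{(\beta_\circ\cdot\cB_\circ)^2}\,\beta_\circ\otimes\beta_\circ\right),\qquad\gamma=\alpha_\circ b_0,
\]
so that $(X_\circ^*w)\cB_\circ=\psi_\circ\alpha_\circ b_0$. We extend $w$ by zero and let $w_\phi$ be its orthogonal projection onto $E$. We have $\|w\|\le C\|\phi\|$ and $\|w\|_{H^{k-2}}\le CK^{k-2}\|\phi\|$. Therefore
\begin{equation}\label{eq:w}
\|w_\phi\|\le C\|\phi\|,\qquad \|w-w_\phi\|_{C^n}\le CK^{-2(k-n-4)}K^{k-2}\|\phi\|\le K^{-1}\|\phi\| .
\end{equation}
Restriction to $v=0$ shows that $\|\phi\|\le C\|w\|_{C^0}$, so the linear map $\phi\mapsto w_\phi$ is injective. Its range $E'\subset E$ has dimension at least $K$.

\paragraph{Step 4: the slices of $\Xi'$ are small.}
Let $\xi,\xi'\in\Xi'$ satisfy $\xi-\xi'=K^rw_\phi$. Take data for them in the cell, and let $u$ and $u'$ be given by Lemma~\ref{le:lin}. The operator $D$ is the same for both, so $u-u'$ solves \eqref{eq:sys} with the coefficients of the first datum, $F=0$, and sources that we now compute.

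The coefficients of the two systems differ by slow functions that are $O(K^{-d-2})$ in $C^n$. By \eqref{eq:size}, this contributes $O(K^{-r-2})$ in the norm $\|\tilde\chi\cdot\|_*$ of Proposition~\ref{pr:res}. Replacing the operators $\cL$ of the two data by $\cL_\circ$ costs the same amount, as do the slow terms and the remainders in \eqref{eq:source}. The sources are thus $\cL_\circ(\mathsf h(w_\phi))+O(K^{-r-2})$. By the definition of $w$, by \eqref{eq:w}, and because the first datum is within $K^{-d-2}$ of the reference one, they are equal to
\[
(\bar\alpha b_0,H_0)+O\big(K^{-r-2}+K^{-1}\|\phi\|\big).
\]
Proposition~\ref{pr:res} gives $\|\phi\|\le CK^{-r-3/2}+CK^{-1/2}\|\phi\|$. For large $K$ we conclude that
\[
\|\xi-\xi'\|\le CK^r\|\phi\|\le1 .
\]
Every slice of $\Xi'$ parallel to $E'$ is therefore contained in a cube of side $1$. By Fubini's theorem, the Gaussian measure of $\Xi'$ is at most $(2\pi)^{-\dim E'/2}\le2^{-K}$. \qed

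\section{A consequence in Euclidean space}\label{sec:euclid}

Proposition~\ref{pr:reg} also applies when the metric is not perturbed.

\begin{corollary}\label{co:euclid}
A generic smooth embedded torus in Euclidean $\R^3$ is not a pressure torus with non-zero shear of any equilibrium defined in a neighborhood of it.
\end{corollary}

\begin{proof}
By Proposition~\ref{pr:coord}, such a pressure torus is the image of $X(v_0,\cdot)$ for a datum of some class, with $v_0$ in one of countably many compact intervals interior to $I$. For each class and interval, Proposition~\ref{pr:reg} with $\eps=0$ shows that these maps form a bounded subset of $C^\infty(\T^2)$.

Write the tori near a fixed torus $\Sigma$ as normal graphs, and let $\pi$ be the normal projection onto $\Sigma$. We split the maps further according to an integer bound on the $C^1$ norm of $(\pi\circ X(v_0,\cdot))^{-1}$. The graph functions then lie in a countable union of bounded subsets of $C^\infty(\Sigma)$, and bounded subsets of this space are nowhere dense.
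\end{proof}

\section{Conclusion and perspectives}\label{sec:concl}

For a generic metric, the tori of Arnold's theorem can only occur with a locally constant rotational transform. In particular, the Euclidean metric is a $C^\infty$ limit of conformally flat metrics that carry no sheared pressure torus at all. The sheared equilibria of \cite{Lan} thus have no sheared counterpart after an arbitrarily small change of the geometry, whatever the profiles.

The following questions are not settled by this article.
\begin{itemize}
\item We perturb the metric, not the boundary of a Euclidean domain. Corollary~\ref{co:euclid} needs the equilibrium on both sides of the torus, because the weights $W_\pm$ are not compatible with a boundary condition.
\item Our theorems do not exclude families with constant rotational transform, for which Lemma~\ref{le:transport} is not available.
\item The number $k$ of derivatives that we use grows with the ratio of the current to the shear. The proof therefore gives no statement for all equilibria of one fixed finite regularity.
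\end{itemize}

\appendix
\section{Construction of flux coordinates}\label{app}

We prove Proposition~\ref{pr:coord}. Restrict the family so that the shear does not vanish. On a dense set of tori the periods of $\sigma_\psi$ are then rationally independent, and the field lines of these tori are dense in them. Every continuous first integral of $B$ is therefore a function of $\psi$. This applies to $p$. After a further restriction, either $p'$ has no zero or $p$ is constant. Let $J$ be the Riemannian curl of $B$.

We use the Liouville--Arnold construction: if two commuting and pointwise independent vector fields are tangent to the tori, then near any one torus there are smooth angles in which their components depend only on $\psi$.

Suppose that $p'\neq0$. By \eqref{eq:mhs}, $B$ and $J$ are independent and tangent to the tori. They commute, because they are divergence-free and $J\times B$ is a gradient. In the resulting angles, both fields annihilate the volume density $\cJ$, which thus depends only on $\psi$. The same is then true of $\cB=\cJ B$ and $\cC=\pm\cJ J$. This is case (H).

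Suppose that $p$ is constant. Then $J=\lambda B$, where $\lambda$ is a first integral and hence a function of $\psi$. Set $\omega=i_B\mathrm{vol}$ and $\beta=B^\flat$, so that $d\beta=\lambda\omega$. Let $Z_1=B/|B|^2$, and define $Z_2$ by $i_{Z_2}\omega=d\psi$ and $\beta(Z_2)=0$. These fields are independent and tangent to the tori. The flow of $Z_1$ preserves $\omega$, $\beta$ and $\psi$, so it preserves $Z_2$. In the resulting angles $\partial_i=c_{i1}(\psi)Z_1+c_{i2}(\psi)Z_2$, which gives $i_{\partial_i}\omega=c_{i2}\,d\psi$ and $\beta(\partial_i)=c_{i1}$. Thus $\omega$ and the angular components of $\beta$ depend only on $\psi$. By $d\beta=\lambda\omega$, so does $\nabla_\theta\big(\beta(\partial_\psi)\big)$, which then vanishes by periodicity. This is case (F).

Finally, choose a torus with rational transform and a change of angles in $GL_2(\Z)$ that makes $B$ parallel to $\partial_1$ on it. Since the shear is non-zero, $v=B^2/B^1$ is a radial coordinate near this torus, and we obtain \eqref{eq:nf}. For a prescribed pressure torus with non-zero shear, choose the angles instead so that $|B^2/B^1|<\frac14$ on it. \qed

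\end{document}
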